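\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=2.6cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\upshape(\roman*),itemsep=1pt}

\newtheorem{ithm}{Theorem}[section]
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\pol}{pol}
\newcommand{\bpol}{\overline{\mathrm{pol}}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\sg}{\mathrm{sg}}
\newcommand{\cts}{\mathrm{cts}}
\newcommand{\Z}{\mathbb Z}
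\newcommand{\F}{\mathbb F}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\zlt}{Z_{\mathrm{LT}}}
\newcommand{\zok}{Z_{\cO_K}}
\newcommand{\zgen}{Z_{\cO_K}^{\mathrm{gen}}}
\newcommand{\hO}{\widehat\Omega}
\newcommand{\bb}[1]{\llbracket #1\rrbracket}
\newcommand{\pp}[1]{(\mkern-3mu(#1)\mkern-3mu)}
\newcommand{\smat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\title{Irreducible mod $p$ representations of the mirabolic group\\ and a conjecture of Fargues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K\neq\Qp$ be a finite extension of $\Qp$ and $P=\smat{K^\times}{K}{0}{1}$. For $K$ unramified quadratic and $p>2$, Breuil, Herzig, Hu, Kozio\l, Morra, Schraen and Shin attached to a $2$-dimensional mod $p$ Galois representation $\rho$ an infinite-dimensional smooth representation of $P$. For every $p$, every $K$ and $\rho$ of any dimension, we construct a smooth representation of $P$ which determines $\rho$ and is irreducible exactly when $\rho$ is. In their setting we determine the structure of their representation. It is irreducible if $\rho$ is. If $\rho$ is generic reducible, it is an extension of an irreducible representation by a $4$-dimensional one, so it is not the restriction of the expected supersingular representation. We also prove the conjecture of Fargues on global sections which they quote. The main tool is an almost purity theorem for the Abel--Jacobi map.
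\end{abstract}

\tableofcontents

\section{Introduction}

Let $p$ be a prime number, $K$ an extension of $\Qp$ of finite degree $d$, and $G_K$ its absolute Galois group. Representations are over $k:=\overline{\F}_p$ unless we say otherwise. Put $P:=\smat{K^\times}{K}{0}{1}$ and $N:=\smat1K01$. When $K=\Qp$, Colmez \cite{Col} attaches an irreducible smooth representation of $P$ to each irreducible representation of $G_K$, as a quotient of its perfectoid $(\varphi,\Gamma)$-module. Berger and Vienney \cite{BV} showed that all infinite-dimensional irreducible smooth representations of $P$ arise in this way. An analog for $d>1$ is of interest for the mod $p$ Langlands correspondence, because a supersingular representation of $\GL_2(K)$ remains irreducible on $P$ and is determined by this restriction and its central character \cite{Pas}.

We assume from now on that $d\geq2$. The geometric input is the map
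\[m:\zlt\longrightarrow\zok\]
of Fargues \cite{Far}. Here $\zlt$ is the product of $d$ punctured perfectoid Lubin--Tate discs, and $\zok$ is the punctured adic spectrum of the completed group ring $\Lambda$ of $N$. The group $(K^\times)^d\rtimes S_d$ acts on $\zlt$, and $m$ is the quotient by the kernel $G$ of the product map to $K^\times$.

Let $\Rep$ be the category of finite-dimensional representations of $G_K^d\rtimes S_d$ with open kernel. Each $V\in\Rep$ defines an equivariant vector bundle $\cF_V$ on $\zlt$ (\S~\ref{setup}), and we put
\[D^+(V):=H^0(\zlt,\cF_V)^G.\]
If $K$ is unramified, $m$ is a $G$-torsor over a certain affinoid $\zgen=\Spa(A_\infty,A_\infty^\circ)$, and we write $D_{A_\infty}(V)$ for the sections of $(m_*\cF_V)^G$ over it. For $V=\rho^{\boxtimes d}$ this is the module $D^\otimes_{A_\infty}(\rho)$ of \cite{BHHMS}.

Suppose for a moment that $K$ is unramified, $d=2$, $p>2$ and $\dim\rho=2$. Let $V_\rho:=\rho\boxtimes\rho$ if $\rho$ is irreducible, and $V_\rho:=(\chi_1\boxtimes\chi_2)\oplus(\chi_2\boxtimes\chi_1)$ if $\rho$ has semisimplification $\chi_1\oplus\chi_2$. The authors of \cite{Loc} use a Mayer--Vietoris sequence to define maps
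\begin{equation}\label{comp}
D_{A_\infty}(V_\rho)\xrightarrow{\ \delta\ }H^1_{\cts}\big(G,\cF_{V_\rho}(\zlt)\big)\xrightarrow{\ \res\ }H^1\big((p,p^{-1})^\Z,\cF_{V_\rho}(\zlt)\big)^G.
\end{equation}
Let $\Sigma(\rho)$ be the image of the composition, seen as a quotient of the $P$-representation $D_{A_\infty}(V_\rho)$. Their main theorem \cite[Thm.~1.5]{Loc} says that $\Sigma(\rho)$ is smooth, infinite-dimensional and divisible by the coordinates of $\Lambda$. They ask whether, up to twist, it is the restriction to $P$ of the supersingular representation which accompanies $\rho$ in the cohomology of Shimura curves \cite[Question~4.3.2]{Loc}. This would force $\Sigma(\rho)$ to be irreducible.

Our main result removes the restrictions on $p$, $K$ and $\dim\rho$, and replaces infinite-dimensionality by irreducibility and full faithfulness.

\begin{ithm}\label{main}
For every $p$ and every finite extension $K\neq\Qp$ there is a functor $V\mapsto\Pi(V)$ from $\Rep$ to smooth representations of $P$, preserving injections and surjections, with the following properties.
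\begin{enumerate}
\item We have $\Pi(V)^N=0$ and $\Pi(V)_N=0$. If $V\neq0$, then $\Pi(V)$ is infinite-dimensional.
\item $\Pi(V)$ is irreducible if and only if $V$ is irreducible.
\item We have $\Hom_N(\Pi(V_1),\Pi(V_2))=D^+(V_1^\vee\otimes V_2)$, and $\Pi$ is fully faithful.
\item If $p>d$, then $V'\mapsto\Pi(V')$ is a bijection from the subrepresentations of $V$ onto the subrepresentations $\pi\subseteq\Pi(V)$ with $\pi_N=0$. Moreover $N$ acts trivially on the kernel of $\Pi(V)/\Pi(V')\to\Pi(V/V')$.
\item If $K$ is unramified, there is a natural $\Lambda$-linear $P$-equivariant surjection $D_{A_\infty}(V)\to\Pi(V)$.
\end{enumerate}
\end{ithm}

The restriction of $\rho^{\boxtimes d}$ to one factor $G_K$ is a multiple of $\rho$. By the Krull--Schmidt theorem we deduce:

\begin{icor}
Let $\rho$ be a continuous representation of $G_K$ of any finite dimension. Then $\Pi(\rho^{\boxtimes d})$ determines $\rho$, and it is irreducible if and only if $\rho$ is.
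\end{icor}

Both assertions fail for $D^\otimes_{A_\infty}(\rho)$, see \cite[Rk.~2.2.6]{Loc}. Next we compare $\Pi(V_\rho)$ with $\Sigma(\rho)$.

\begin{ithm}\label{quad}
Assume that $K$ is unramified, $d=2$, $p>2$ and $\dim\rho=2$. The map $\delta$ in \eqref{comp} is surjective, and $\Sigma(\rho)/\Sigma(\rho)^N\cong\Pi(V_\rho)$.
\begin{enumerate}
\item If $\rho$ is irreducible, then $\Sigma(\rho)^N=0$. Thus $\Sigma(\rho)$ is irreducible and determines $\rho$.
\item If $\rho$ is reducible and $\chi:=\chi_1\chi_2^{-1}\neq1$, then $\Sigma(\rho)/\Sigma(\rho)^N$ is irreducible and
\[\Sigma(\rho)^N\cong H^1(G_K,\chi)\oplus H^1(G_K,\chi^{-1}).\]
This space has dimension at least $4$, with equality unless $\chi$ or $\chi^{-1}$ is the cyclotomic character.
\end{enumerate}
\end{ithm}

So \cite[Question~4.3.2]{Loc} has a negative answer for reducible $\rho$, and $\Sigma(\rho)$ should be replaced there by $\Pi(V_\rho)$. Our arguments are purely local. We do not prove that $\Pi(V_\rho)$ is the restriction of a representation of global origin.

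The last theorem concerns $D^+(V)$. Fargues conjectures that $(m_*\cF)^G$ is generated by its global sections for every equivariant vector bundle $\cF$; we use the formulation in \cite[Rk.~3.3.13]{Loc}. Even the non-vanishing of $D^+(V_\rho)$ is left open in \cite{Loc}, and the computations reported in \cite[\S~1]{BHHMS} gave no evidence for it when $\rho$ is irreducible.

\begin{ithm}\label{fargues}
For every $V\in\Rep$ the sheaf $(m_*\cF_V)^G$ is generated by its global sections, and the $\Lambda$-module $D^+(V)$ has generic rank $\dim V$. For $K$ unramified and finite coefficient fields, the same holds for all $(K^\times)^d\rtimes S_d$-equivariant vector bundles on $\zlt$. Thus the conjecture of Fargues is true.
\end{ithm}

Generation is meant in the usual sense for sheaves of modules, without completions. We now describe the two steps of the proofs.

The first step is an almost purity theorem (Theorem \ref{purity}). It implies that taking invariants under $G\cap(\cO_K^\times)^d$ in the perfectoid power series ring in the Lubin--Tate variables is exact up to modules killed by the maximal ideal of $\Lambda$. The difficulty lies along the diagonals, where $m$ is not a torsor. We pass to the zero locus of the universal section of $\cO(d)$ on the Fargues--Fontaine curve. Over the cyclotomic tower this locus is a perfectoid quotient of an annulus, by a theorem of Bhatt and Scholze. The obstruction to purity is then the cokernel of a single operator $\gamma-1$. It vanishes on each fiber, and a computation in the spirit of Tate \cite{Tate} shows that it is close enough to being finitely generated for this to suffice.

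The second step uses Poincar\'e series over the discrete part of $G$. Applied to functions, they produce enough sections for Theorem \ref{fargues}. Applied to polar parts of Laurent series, they define $\Pi(V)$. The module of polar parts is simple over a large skew group ring when $V$ is irreducible, and almost purity lets us pass to invariants as in the Galois theory of rings.

Along the way we show that the quotient of $\zlt$ by $G\cap(K^\times)^d$ is a perfectoid space (Proposition \ref{quotient}). This is reminiscent of \cite[Thm.~10.11]{BS} on integral algebras over perfectoid rings, but here no such algebra is given in advance. Other perfectoid quotients of Banach--Colmez spaces, in slope less than $1$, were recently obtained by Yi \cite{Yi} by a different method.

\section{Preliminaries}

We fix the geometric setting and prove some lemmas of commutative algebra. All exponents lie in $\Z[1/p]$, and $\epsilon$ denotes a positive one. Unadorned tensor products are over $k$.

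\subsection{The map \texorpdfstring{$m$}{m} and the bundles \texorpdfstring{$\cF_V$}{F(V)}}\label{setup}

We recall the theorem of Fargues and express $D^+(V)$ in terms of power series.

Let $\F_q$ be the residue field of $K$ and $\varpi$ a uniformizer, equal to $p$ if $K$ is unramified. Choose coordinates $k\bb{\cO_K}=k\bb{Y_1,\dots,Y_d}$; for unramified $K$ we take the $Y_\sigma$ of \cite{Loc}. Then
\[\Lambda:=\varprojlim_n k[K/p^n\cO_K]=k\bb{Y_1^{1/p^\infty},\dots,Y_d^{1/p^\infty}}.\]
Its maximal ideal $\m$ is generated by the $Y_i^\epsilon$, and $\m^2=\m$. A smooth representation of $P$ is a discrete $\Lambda$-module $\pi$ with a smooth semilinear action of $K^\times$. We have $\pi^N=\pi[\m]$ and $\pi_N=\pi/\m\pi$.

Let $E_0=k\pp{T^{1/p^\infty}}$ be the tilt of the completion of $K^{\mathrm{ab}}$, where $T$ is the Lubin--Tate variable. The space $\Spa E_0$ parametrizes the nonzero sections of $\cO(1)$ on the Fargues--Fontaine curve of $K$, and the section attached to a point vanishes at the corresponding untilt \cite[\S~II.2]{FS}. Over $k$, the bundle $\cO(d)$ is the pullback of $\cO(1)$ from the curve of $\Qp$. By means of the trace form of $K$, its nonzero sections are therefore parametrized by the analytic locus $\zok$ of $\Spa\Lambda$. Put $\zlt:=(\Spa E_0)^d$ and let $m$ be the multiplication of sections. By \cite[Lemma~7.6]{Far}, $m$ induces an isomorphism of pro-\'etale sheaves $\zlt/\underline G\cong\zok$.

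Given finitely many objects of $\Rep$, choose a finite Galois extension $K'/K$ such that $G_{K'}^d$ acts trivially on them. Let $E=k\pp{t^{1/p^\infty}}$ be the tilt of the completion of $K'K^{\mathrm{ab}}$, and let $H:=\Gal(E/E_0)$. Let $W$ be the Weil group of $K'K^{\mathrm{ab}}/K$ and $I$ its inertia subgroup. We make $W$ act $k$-linearly on $E$ by composing the Galois action with the appropriate power of the $q$-Frobenius. Then $W/H=K^\times$ acts on $E_0$ in the usual way, with $\varpi(T)=T^q$. Put
\[\cW:=W^d\rtimes S_d,\qquad \cG:=\ker(\cW\to K^\times),\qquad \cG_0:=\cG\cap I^d,\]
\[R:=k\bb{t_1^{1/p^\infty},\dots,t_d^{1/p^\infty}},\qquad u:=t_1\cdots t_d,\qquad \n:=\bigcup_\epsilon u^\epsilon R.\]
Let $R_{\geq r}$ be the ideal of series whose monomials have total degree at least $r$. For $g\in\cW$ and $a\in\Z[1/p]^d$ we have $g(t^a)\in t^{g(a)}R^\times$, where $g(a)$ is obtained by permuting the $a_i$ and multiplying them by powers $q^{n_i}$. This identifies $\cG/\cG_0$ with $\{(n_i)\in\Z^d:\sum n_i=0\}\rtimes S_d$.

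The space $Z_E:=(\Spa E)^d$ is the locus $u\neq0$ in $\Spa R$. The group $W^d$ acts freely on it, and it is an $H^d$-torsor over $\zlt$. We define $\cF_V$ as the descent of $\cO_{Z_E}\otimes V$.

Let $m_E:Z_E\to\zok$ be the composite map. By the theorem of Fargues, the points of $Z_E$ above a geometric point of $\zok$ form one $\cG$-orbit, and $\cO(m_E^{-1}S)^{\cG}=\cO(S)$ for $S\subseteq\zok$ open. Moreover $\Lambda=\cO(\zok)$ maps continuously to $R$, and
\[\Lambda=R^{\cG}.\]
For these facts see \cite[Prop.~3.3.4, Lemma~3.3.6]{Loc}, whose proofs do not use that $K$ is unramified. We also have:
\begin{equation}\label{positive}
\text{every monomial of an element of $\m\subset R$ involves all the variables.}
\end{equation}
It suffices to see this for $E=E_0$. If a nonconstant monomial did not involve $T_j$, the element of $G$ with entry $\varpi^{d-1}$ in position $j$ and $\varpi^{-1}$ elsewhere would produce infinitely many monomials of bounded degree.

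The coordinates of an element of $D^+(V)=(\cO(Z_E)\otimes V)^{\cG}$ are fixed by a subgroup of finite index of $\cG$. They are thus integral over $\Lambda$, hence bounded by $1$, hence in $R$. So
\[D^+(V)=(R\otimes V)^{\cG}.\]

\subsection{Traces}

We introduce the language in which almost purity will be stated.

Let a profinite group $\Gamma$ act on a ring $B$. We call $\lambda\in B^\Gamma$ a \emph{$\Gamma$-trace} if for each open subgroup $\Gamma'$ there is $\alpha\in B^{\Gamma'}$ with $\Tr_{\Gamma/\Gamma'}(\alpha)=\lambda$. It is enough to consider small normal $\Gamma'$. The traces form an ideal of $B^\Gamma$. They are preserved by equivariant ring homomorphisms and by external tensor products.

\begin{lem}\label{traces}\
\begin{enumerate}
\item A $\Gamma$-trace is a $\Gamma_1$-trace for every closed subgroup $\Gamma_1$.
\item Assume that the action is smooth and that $\Gamma_1$ is closed and normal. If $\lambda_1\in B^\Gamma$ is a $\Gamma_1$-trace and $\lambda_2$ is a $\Gamma/\Gamma_1$-trace in $B^{\Gamma_1}$, then $\lambda_1\lambda_2$ is a $\Gamma$-trace.
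\item Let $L$ be the completion of a Galois extension, with group $\Gamma$, of a perfectoid field $L_0$ of characteristic $p$. Every topologically nilpotent element of $L_0$ is a $\Gamma$-trace in $\cO_L$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Gamma'$ be open and normal. For (i), sum the translates of $\alpha$ over representatives of $\Gamma_1\Gamma'\backslash\Gamma$. For (ii), choose $\alpha_1\in B^{\Gamma_1\cap\Gamma'}$ of trace $\lambda_1$. Shrink $\Gamma'$, without changing $\Gamma_1\cap\Gamma'$, until it fixes $\alpha_1$. If $\alpha_2\in B^{\Gamma_1\Gamma'}$ has trace $\lambda_2$, then $\Tr_{\Gamma/\Gamma'}(\alpha_1\alpha_2)=\lambda_1\lambda_2$. For (iii), the trace of the ring of integers of a finite subextension is a nonzero ideal stable under $p$-th roots.
\end{proof}

\subsection{Three lemmas on perfect rings}

The first lemma turns inequalities into ideal membership. Its first part is the Brian\c con--Skoda argument of Hochster and Huneke \cite{HH}, and its second part is a standard argument on derived complete rings.

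\begin{lem}\label{division}
Let $B$ be a perfect ring which is complete for the ideal $(b_1,\dots,b_s)$. Let $h$ belong to this ideal and let $f_1,\dots,f_r\in B$. Assume that $|h|\leq\max_i|f_i|$ at all analytic points of $\Spa(B,B)$.
\begin{enumerate}
\item For all $n$ we have $h^{r+s+1}\in\mathfrak a_n:=(f_1,\dots,f_r,b_1^n,\dots,b_s^n)$.
\item If $s=1$, then $h^{2r+4}\in\mathfrak a:=(f_1,\dots,f_r)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Take any valuation on $B$ bounded by $1$, and put $\beta:=\max|b_j|$. We claim that $|h|\leq\max(|f_1|,\dots,|f_r|,\beta^n)$. This is clear if $\beta\in\{0,1\}$. Otherwise, replacing by $0$ the values smaller than all powers of $\beta$ gives an analytic point, and the claim follows from the hypothesis. By the valuative criterion $h$ is integral over $\mathfrak a_n$. So there is $c$ with $h^{c+j}\in\mathfrak a_n^j$ for all $j$. If $p^e\geq c$, then $h^{(r+s+1)p^e}$ lies in $\mathfrak a_n^{(r+s)p^e}$, hence in the ideal generated by the $p^e$-th powers of the $r+s$ generators. Now take $p^e$-th roots.

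(ii) Write $h':=h^{r+2}=x_n+b_1^ny_n$ with $x_n\in\mathfrak a$. Then $x_{n+1}-x_n\in\mathfrak a\cap b_1^nB$, so $(x_{n+1}-x_n)h'\in b_1^n\mathfrak a$. By completeness $h'^2=x_1h'+\sum_{n\geq1}(x_{n+1}-x_n)h'$ lies in $\mathfrak a$.
\end{proof}

On an affinoid perfectoid space, an inequality $|h|\leq\max|f_i|$ at the rank one points holds at all points once $h$ is multiplied by a pseudo-uniformizer. The next lemma bounds the number of functions $f_i$ which are needed.

\begin{lem}\label{generic}
Let $A$ be a perfectoid algebra over $\F_p\pp{Y^{1/p^\infty}}$. Assume that at each rank one point the residue field of the valuation ring has transcendence degree less than $d$ over $\F_p$. Let $g_1,\dots,g_d,f_1,\dots,f_r\in A$, where the $f_j$ have no common zero. For each $\epsilon$ there are $c_{ij}\in\F_p[Y^{1/p^\infty}]$ such that, at all rank one points,
\[\max_i\Big|g_i+\sum_jc_{ij}f_j\Big|\geq|Y|^\epsilon\max_j|f_j|.\]
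\end{lem}
\begin{proof}
Let $X_l$ be the compact subset of the Berkovich spectrum where all $|g_i|$ and $|f_j|$ are at most $|f_l|$. Outside the $X_l$ the inequality is automatic. For $y\in X_l$, the reductions of $x_i:=g_i/f_l$ and $x_j':=f_j/f_l$ define a point $\bar y$ of the scheme $\mathbb A^{d+r}_{\F_p}$. Let $\overline X_l$ be the Zariski closure of the set of these points. The preimage in $X_l$ of a principal open subset is closed. By compactness, each generic point of $\overline X_l$ is therefore of the form $\bar y$, so $\dim\overline X_l<d$.

Regard the $c_{ij}$ as variables and put $L_i:=x_i+\sum_jc_{ij}x'_j$. As $x_l'=1$ on $\overline X_l$, the $L_i$ cut out a subscheme of $\overline X_l\times\mathbb A^{dr}$ of dimension less than $dr$. Hence there is a nonzero $\Psi\in\F_p[c_{ij}]$ which, for each $l$, lies in the ideal generated by the $L_i$ and finitely many equations of $\overline X_l$. After decreasing $\epsilon$, these equations have absolute value less than $|Y|^\epsilon$ on $X_l$. It is then enough to find $c_{ij}$ with $|\Psi(c)|\geq|Y|^\epsilon$. Choose $c_{ij}\in\F_p[Y]$ with $\Psi(c)\neq0$ and replace them by their $p^n$-th roots for large $n$.
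\end{proof}

The hypothesis on residue fields holds for affinoids in $\zok$, which is covered by perfectoid polydiscs of dimension $d-1$ over the fields $k\pp{Y_i^{1/p^\infty}}$. It passes to integral extensions and to rational localizations.

The last lemma holds even when $p$ divides the order of the group. Its proof uses an idea from the theory of algebraic Frobenius modules of Bhatt and Lurie \cite{BL}.

\begin{lem}\label{finite}
Let $Q$ be a finite group, $V$ a finite-dimensional $k[Q]$-module, and $B\to B'$ a $Q$-equivariant surjection of perfect $k$-algebras. Then $(B\otimes V)^Q\to(B'\otimes V)^Q$ is surjective.
\end{lem}
\begin{proof}
The kernel $\mathfrak b$ is the radical of the ideal generated by $\mathfrak b^Q$. That ideal is stable under $p$-th roots, so it equals $\mathfrak b$. A lift $s\in B\otimes V$ of a given invariant is thus invariant modulo finitely many elements of $\mathfrak b^Q$. By induction we may assume that $\mathfrak b=(b^{1/p^\infty})$ with $b\in B^Q$. Replacing $b$ by a root, write $(g-1)s=b^3c_g$. As $B$ is reduced, $g\mapsto bc_g$ is a cocycle. Its class $x\in H^1(Q,B\otimes V)$ is killed by $b^2$.

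Since $V$ is defined over a finite field, a power $\varphi$ of Frobenius acts bijectively on $B\otimes V$ and commutes with $Q$. The coordinates of the cocycle are integral over a finitely generated subring $B_0\subseteq B^Q$, so the $\varphi^n(x)$ for $n\geq0$ span a finite $B_0$-module. Each of them is killed by a power of $b$, so a single power $b^e$ kills all of them. Then $\varphi^{-n}(b^e)x=0$ for all $n$, whence $bx=0$. Thus $b^2c_g=(g-1)s'$ for some $s'$, and $s-bs'$ is an invariant lift.
\end{proof}

\section{Almost purity for the map \texorpdfstring{$m$}{m}}

We prove that every element of $\m$ is a $\cG_0$-trace in $R/R_{\geq n}$. Let $Y$ be one of the $Y_i$ and put $F:=k\pp{Y^{1/p^\infty}}$. In this section ``almost'' refers to the maximal ideal of $\cO_F$.

\subsection{The zero locus of the universal section}

We show that $\gamma-1$ is almost surjective on the cyclotomic cover of this locus.

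Let $S=\Spa(A,A^\circ)\subset\zok$ be defined by $|Y_j|\leq|Y|^{1/p^e}\neq0$ for all $j$, for some $e\geq0$. It is a perfectoid closed polydisc over $F$. Let $\cY_S$ be the adic space over $\breve{\mathbb Q}_p$ whose quotient by Frobenius is the relative Fargues--Fontaine curve of $\Qp$. Its diamond is $S\times_k\Spd\breve{\mathbb Q}_p$ \cite[\S~II.1]{FS}. The universal section of $\cO(d)$ is a function on $\cY_S\otimes_{\breve{\mathbb Q}_p}\breve K$. Let $\nu\in\cO(\cY_S)$ be its norm. It is nonzero above each geometric point of $S$.

Let $E_c=k\pp{\tau^{1/p^\infty}}\subseteq E_0$ be the tilt of the completion of $\Qp^{\mathrm{ab}}$, and $\cO_c$ its ring of integers. An element $c\in\Z_p^\times$ acts by $\gamma_c(1+\tau)=(1+\tau)^c$. Write $\Z_p^\times=\mu\times\Gamma$ with $\mu$ finite and $\Gamma=1+2p\Z_p$, and let $\gamma$ be a topological generator of $\Gamma$.

The base change of $\cY_S$ to the completion of $\Qp^{\mathrm{ab}}$ is perfectoid with tilt $S\times_k\Spa E_c$. For an interval $J=[r_1,r_2]$ with endpoints in $\Z[1/p]_{>0}$, let $B_J$ be the ring of the affinoid $|Y|^{r_2}\leq|\tau|\leq|Y|^{r_1}$ in this tilt. We use the following theorem of Bhatt and Scholze \cite[Thm.~7.4, Rk.~7.5]{BS}: the zero locus of an ideal in an affinoid perfectoid space is affinoid perfectoid, and the restriction of power-bounded functions to it is almost surjective, before and after tilting. Applied to $\nu$, it gives a $\Z_p^\times$-equivariant perfectoid quotient $C_J$ of $B_J$ such that $B_J^\circ\to C_J^\circ$ is almost surjective.

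\begin{lem}\label{tate}
Let $b<b'$ and $\eta\in p^\Z$. The image of $\tau^{b+\eta}\cO_c$ in the cokernel of $\gamma-1$ on $\tau^b\cO_c/\tau^{b'}\cO_c$ is finite-dimensional over $k$.
\end{lem}
\begin{proof}
Put $[x]:=(1+\tau)^x$ for $x\in\Qp$. The image is spanned by the $\tau^{b+\eta}[x]$. If $|x|_p$ is large, then $c:=1+\eta/x$ lies in $\Gamma$ and fixes $\tau^b$ modulo $\tau^{b'}$. Hence
\[(\gamma_c-1)(\tau^b[x])\equiv\tau^b([x+\eta]-[x])=\tau^{b+\eta}[x].\]
As the action is smooth, this class is in the image of $\gamma-1$. The remaining $x$ lie in a compact set and give finitely many classes.
\end{proof}

\begin{prop}\label{key}
Fix $n\geq1$ and put $M_J:=C_J^\circ/(Y^nC_J^\circ+(\gamma-1)C_J^\circ)$. If $J$ lies in the interior of $J'$, the map of $A^\circ$-modules $M_{J'}\to M_J$ is almost zero.
\end{prop}
\begin{proof}
\textbf{Step 1.} Let $A\to C$ be a continuous map to an algebraically closed perfectoid field. We show that $M_{J'}\otimes_{A^\circ}\cO_C$ is almost zero.

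By \cite[Prop.~6.18]{Sch12}, $(C_{J'}^\circ/Y^n)\otimes_{A^\circ}\cO_C$ is almost the reduction modulo $Y^n$ of the ring of power-bounded functions on the fiber of $\Spa C_{J'}$ over $\Spa C$. On a quasi-compact part of $\cY_C$ the function $\nu$ has finitely many zeros, and their residue fields are untilts of $C$ \cite[\S~II.1]{FS}. The cyclotomic tower splits over them. So the fiber is a finite union of copies of $\underline{\Z_p^\times}\times\Spa C$. The claim follows because $\gamma-1$ is surjective on the locally constant functions $\Z_p^\times\to\cO_C/Y^n$.

\textbf{Step 2.} Fix an exponent $\kappa>0$ and let $L\subseteq M_J$ be the image of $Y^\kappa M_{J'}$. We show that there is an integer $r\geq1$ such that, for every $\epsilon$, some $A^\circ$-submodule $L_\epsilon$ with $r$ generators satisfies $Y^\epsilon L\subseteq L_\epsilon\subseteq L$.

Write $J'=[r_1,r_2]$. Modulo $Y^n$, the $A^\circ$-module $B_{J'}^\circ$, and hence $C_{J'}^\circ$, is almost generated by the elements
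\[e_b:=Y^{-\min(r_1b,r_2b)}\tau^b\qquad(b\in\Z[1/p]).\]
As $J$ lies in the interior of $J'$, we have $e_b\in Y^nB_J^\circ$ for $b$ outside a bounded real interval. Choose $\eta\in p^\Z$ with $2\eta r_2\leq\kappa$. For $b$ in that interval, take $b_0\in\eta\Z$ with $b_0+\eta\leq b<b_0+2\eta$. Only finitely many $b_0$ occur, and
\[Y^\kappa e_b\in\cO_F\cdot e_{b_0}\tau^\eta\cO_c,\qquad e_{b_0}\cO_c\subseteq B_J^\circ.\]
Apply Lemma \ref{tate} to each $b_0$, with $b'$ large. It shows that the $\cO_F$-span $L_0$ of the classes of all the $Y^\kappa e_b$ in $M_J$ is contained in a finitely generated $\cO_F$-module, say with $r$ generators.

A submodule of $\cO_F^r$ is a successive extension of $r$ ideals. Each ideal contains a principal ideal with quotient killed by a prescribed $Y^{\epsilon'}$. So for each $\epsilon$ the module $L_0$ has a submodule with $r$ generators containing $Y^\epsilon L_0$. Since $L$ is almost equal to $A^\circ L_0$, the assertion follows.

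\textbf{Step 3.} As $L$ is a quotient of $M_{J'}$, Step 1 shows that $L\otimes_{A^\circ}\cO_C$ is almost zero. Multiplication by $Y^\epsilon$ on $L_\epsilon$ factors through $L$, so $Y^{2\epsilon}$ kills $L_\epsilon\otimes_{A^\circ}\cO_C$. The zeroth Fitting ideal $\mathfrak f\subseteq A^\circ$ of $L_\epsilon$ therefore satisfies $Y^{2r\epsilon}\in\mathfrak f\cO_C$ for every $C$.

By compactness of the Berkovich spectrum and Lemma \ref{generic}, there are $f_1,\dots,f_d\in\mathfrak f$ with $|Y|^{3r\epsilon}\leq\max|f_i|$ on $S$. Lemma \ref{division}(ii) gives $Y^{3r\epsilon(2d+4)}\in\mathfrak f$. Since $\mathfrak f$ kills $L_\epsilon$, the module $L$ is killed by $Y^{(3r(2d+4)+1)\epsilon}$. The integer $r$ does not depend on $\epsilon$, so $L$ is almost zero. As $\kappa$ was arbitrary, we are done.
\end{proof}

\subsection{Construction of traces}

We pull Proposition \ref{key} back to affinoids of $Z_E$, and then pass to $R$. The second passage imitates Bhatt's quantitative form of the perfectoid Riemann extension theorem \cite{Bha}.

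\begin{thm}\label{purity}
Let $n\geq1$.
\begin{enumerate}
\item Let $U\subset Z_E$ be a $\cG_0$-stable rational subset of $\Spa R$ on which $Y$ is invertible. Every $Y^\epsilon$ is a $\cG_0$-trace in $\cO(U)^\circ/Y^n$.
\item Every element of $\m$ is a $\cG_0$-trace in $R/R_{\geq n}$.
\end{enumerate}
\end{thm}
\begin{proof}
(i) Let $\tau'$ be a pseudo-uniformizer of $E_c^\mu$. We first show that every $Y^\epsilon$ is a $\Gamma$-trace in $(C_J^\circ/Y^n)^\mu$. Take $J'$ containing $J$ in its interior. A small power of $\tau'$ divides $Y^\epsilon$ in $(B_{J'}^\circ)^\mu$. By Lemma \ref{traces}(iii), $Y^\epsilon=\Tr_\mu(\beta)$ for some $\beta\in C_{J'}^\circ$. Given $j\geq1$, apply Proposition \ref{key} $p^j-1$ times along a chain of intervals from $J'$ to $J$. We obtain $\alpha\in C_J^\circ/Y^n$ with $(\gamma-1)^{p^j-1}\alpha=Y^\epsilon\beta$. In characteristic $p$ we have
\[(\gamma-1)^{p^j-1}=1+\gamma+\dots+\gamma^{p^j-1},\qquad(\gamma-1)^{p^j}=\gamma^{p^j}-1.\]
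So $\Tr_\mu(\alpha)$ is fixed by $\gamma^{p^j}$ and has trace $Y^{2\epsilon}$. As $\epsilon$ is arbitrary, the assertion follows.

By quasi-compactness we can choose $S$ and $J$ such that the $d$ maps
\[(m_E,\mathrm{pr}_i):U\longrightarrow\zok\times_k\Spa E_c\]
land in $\Spa B_J$. A product of sections of $\cO(1)$ vanishes wherever one factor does, so these maps land in $\Spa C_J$. They are equivariant for the $d$ cyclotomic characters $\cG_0\to\Z_p^\times$. Let $\cG_1$ be the kernel of the resulting map $\cG_0\to(\Z_p^\times/\mu)^d=\Gamma^d$. We obtain a $\cG_0/\cG_1$-equivariant ring homomorphism
\[\big((C_J^\circ/Y^n)^\mu\big)^{\otimes d}\longrightarrow(\cO(U)^\circ/Y^n)^{\cG_1}.\]
By Lemma \ref{traces}(i), $Y^{d\epsilon}$ is a $\cG_0/\cG_1$-trace in the target.

Let $I_c$ be the kernel of $I\to\Z_p^\times/\mu$. The field $E$ is the completion of a Galois extension, with group $I_c$, of a perfectoid field containing $\tau'$. As $\cG_1\subseteq I_c^d$, Lemma \ref{traces}(i),(iii) shows that $\prod_i\mathrm{pr}_i^*(\tau')^{\epsilon'}$ is a $\cG_1$-trace. For small $\epsilon'$ it divides $Y^\epsilon$ in $(\cO(U)^\circ)^{\cG_1}$. By Lemma \ref{traces}(ii), $Y^{(d+1)\epsilon}$ is a $\cG_0$-trace.

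(ii) Let $v$ be the $\cG_0$-invariant valuation of $R$ given by the smallest total degree. Fix $\epsilon$ and an integer $e\geq\max(v(Y),n/\epsilon)$. Let $U$ be the rational subset defined by $|t_j|^e\leq|Y|\neq0$ for all $j$. It contains the point $v$, and it lies in $Z_E$ by \eqref{positive}. Let $\mathfrak j$ be the open ideal $\{v\geq n\}$ of $\cO(U)^\circ$. Then $R/R_{\geq n}$ is a subring of $\cO(U)^\circ/\mathfrak j$.

The closure of $R[(t_j^e/Y)^{1/p^\infty},\,1\leq j\leq d]$ in $\cO(U)$ is open and perfect. It therefore contains all topologically nilpotent elements, and in particular $Y^\epsilon\cO(U)^\circ$. Consider $x=\prod_j(t_j^e/Y)^{c_j}$ with $c_j\geq0$. If $\sum c_j\leq\epsilon$, then $Y^\epsilon x\in R$. Otherwise $v(Y^\epsilon x)\geq e\epsilon\geq n$. Hence
\[Y^{2\epsilon}\cO(U)^\circ\subseteq R+\mathfrak j.\]
Multiplying the elements given by (i) by $Y^{2\epsilon}$, we see that $Y^{3\epsilon}$ is a $\cG_0$-trace in $R/R_{\geq n}$. This holds for every $\epsilon$ and every $Y=Y_i$.
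\end{proof}

\begin{cor}\label{lift}\
\begin{enumerate}
\item Let $\cG_1\subseteq\cG_0$ be a closed subgroup. Let $M$ be a finite direct sum of modules $t^aR\otimes V$, with $a\in\Z[1/p]^d$ and $V$ a finite-dimensional smooth representation of $\cG_1$. Let $\overline M$ be an equivariant quotient $R$-module of $M$ which is killed by some $R_{\geq n}$. Then $\m$ kills the cokernel of $M^{\cG_1}\to\overline M{}^{\cG_1}$.
\item For $U$ as in Theorem \ref{purity}(i), we have $H^1_{\cts}(\cG_0,\cO(U)\otimes V)=0$.
\end{enumerate}
\end{cor}
\begin{proof}
(i) Put $M_0:=\overline M$ and $M_j:=M/R_{\geq n+j}M$ for $j\geq1$. These are smooth $\cG_1$-modules. Let $\tilde x\in M_{j+1}$ lift $x\in M_j^{\cG_1}$. By Theorem \ref{purity}(ii) and Lemma \ref{traces}(i), there is $\alpha\in R/R_{\geq n+j+1}$, fixed by the stabilizer of $\tilde x$, whose trace is $Y^\epsilon$. Then $\Tr(\alpha\tilde x)$ is an invariant lift of $Y^\epsilon x$.

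Now choose positive exponents with $\sum\epsilon_j\leq\epsilon$. Starting from $x_0\in M_0^{\cG_1}$, we find invariants $x_j\in M_j$ lifting $Y^{\epsilon_j}x_{j-1}$. The elements $Y^{\epsilon-\epsilon_1-\dots-\epsilon_j}x_j$ are compatible and define an invariant lift of $Y^\epsilon x_0$ to $M$.

(ii) After scaling, a continuous cocycle $c$ takes values in $\cO(U)^\circ\otimes V$. Modulo $Y^2$ it is inflated from a finite quotient of $\cG_0$. If $\alpha$ has trace $Y$ for this quotient, then $Yc$ is congruent to the coboundary of $b:=-\sum_gg(\alpha)c_g$. So $Yc=\partial b+Y\cdot Yc'$ for a cocycle $c'$ with values in $\cO(U)^\circ\otimes V$. Iterating, we see that $Yc$ is a coboundary.
\end{proof}

\section{Global sections}\label{sections}

We prove Theorem \ref{fargues}. Poincar\'e series first give enough invariant functions to separate points. We then show that each local section is a finite combination of global ones.

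\subsection{Poincar\'e series}

We describe the quotients of $Z_E$ by small subgroups of finite index of $\cG$.

Let $\cG'\subseteq\cG$ be an open subgroup and put $\cG_0':=\cG'\cap\cG_0$. For $x\in\n^{\cG_0'}$ the series $\sum_{g\in\cG'/\cG_0'}g(x)$ converges to an element of $R^{\cG'}$, because the degree of $g(u^\epsilon)$ tends to infinity. For $\cG'=\cG$ we denote this $\Lambda$-linear map by
\[\Theta:\n^{\cG_0}\longrightarrow\m.\]

\begin{lem}\label{independent}
Let $C$ be an algebraically closed perfectoid field over $k$. Let $z_1,z_2,\dots\in Z_E(C)$ lie in one $\cG$-orbit and in distinct $\cG_0'$-orbits, and let $c_1,c_2,\dots\in k$ with $c_1\neq0$. Then $\sum_jc_jx(z_j)\neq0$ for some $x\in\n^{\cG_0'}$.
\end{lem}
\begin{proof}
As above, $x(z_j)\to0$ for $x\in\n$. Let $R^{\mathrm{sm}}$ be the ring of $\cG_0$-smooth vectors of $R$. Choose $\lambda\in\m$ whose constant value on the $\cG$-orbit is nonzero. By Corollary \ref{lift}(i), each $\lambda t_i$ is a limit of elements of $R^{\mathrm{sm}}$. So $R^{\mathrm{sm}}$ separates the points of the orbit.

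Suppose that two points of the orbit agree on $R^{\cG_0'}$. By the invariant theory of finite groups, their restrictions to the invariants of any open normal subgroup of $\cG_0'$ are conjugate under $\cG_0'$. By compactness their restrictions to $R^{\mathrm{sm}}$ are conjugate, hence so are the points. Thus $R^{\cG_0'}$ separates the $z_j$.

Similarly $\lambda u$ is a limit of elements of $uR\cap R^{\mathrm{sm}}$. A close enough approximation has no zero on $\cG_0'z_j$, and the product of its conjugates is an element of $\n^{\cG_0'}$ which is nonzero at $z_j$. So the $z_j$ define distinct nonzero characters of the ideal $\n^{\cG_0'}$ of $R^{\cG_0'}$.

Assume that all the sums vanish. Choose $x\in\n^{\cG_0'}$ with $x(z_1)\neq0$. By independence of characters there is $y\in C\otimes\n^{\cG_0'}$ with $y(z_1)=1$ which vanishes at the finitely many other $z_j$ where $|x(z_j)|\geq|x(z_1)|$. The sum attached to $y(x/x(z_1))^e$ is zero, and it tends to $c_1$ as $e\to\infty$. This is a contradiction.
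\end{proof}

From now on $\cG'$ is open and normal of finite index in $\cG$, is contained in $W^d$, and acts trivially on $V$. Put $Q:=\cG/\cG'$ and $\Lambda':=R^{\cG'}$. As $\cG'$ acts freely, Lemma \ref{independent} with coefficients $\pm1$ shows that
\begin{equation}\label{separate}
\text{$\Lambda'$ separates the $\cG'$-orbits in each geometric fiber of $m_E$.}
\end{equation}
Let $S=\Spa(A,A^+)$ be any affinoid perfectoid open subset of $\zok$ on which some $Y=Y_i$ is invertible. Put $A':=\cO(m_E^{-1}S)^{\cG'}$, so that $A'^Q=A$.

\begin{prop}\label{quotient}
The quotient $m_E^{-1}(S)/\underline{\cG'}$ is affinoid perfectoid. Its ring of functions is $A'=\widehat B[1/Y]$, where $\widehat B$ is the $Y$-adic completion of the subring $B:=A^+\Lambda'$ of $A'$.
\end{prop}
\begin{proof}
The ring $B$ is perfect. It consists of functions bounded by $1$, so $B^Q=A^+$. Let $S'$ be the affinoid perfectoid space defined by $\widehat B[1/Y]$ and the integral closure of $\widehat B$. We have a $Q$-equivariant map $m_E^{-1}(S)/\underline{\cG'}\to S'$ over $S$. Above a geometric point $\Spa(C,C^+)$ of $S$, the points of the source form one $Q$-orbit. Those of the target are the $A^+$-algebra homomorphisms $B\to C^+$, and they also form one $Q$-orbit. By \eqref{separate} the map is bijective on geometric points.

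The space $Z_E$ is the increasing union of the affinoids $\{|t_i|^n\leq|t_j|\ \forall\,i,j\}$. For large $n$ the $\cG'$-translates of such an affinoid cover $Z_E$, and the elements of $\cG'$ which do not move it off itself form a compact set. So $Z_E/\underline{\cG'}$ is quasi-compact and quasi-separated (qcqs), and so is the preimage of $S$ in it. A qcqs map of v-sheaves which is bijective on all geometric points $\Spa(C,C^+)$ is an isomorphism \cite[Lemma~12.5]{ECD}.
\end{proof}

\subsection{The conjecture of Fargues}

We remove the completion from Proposition \ref{quotient} and deduce Theorem \ref{fargues}.

\begin{prop}\label{algebraic}
We have $A'=A\Lambda'$.
\end{prop}
\begin{proof}
\textbf{Step 1.} Fix $a\in A'$ and $g\in Q$, and put $\partial:=g-1$. We show that $\partial a$ lies in the radical of the ideal of $A'$ generated by $\partial\Lambda'$.

We may assume that $a\in Y^2\widehat B$. All inequalities below are at rank one points. For $j\geq0$ let $S_j'\subseteq S'$ be the rational subset $|\partial a|\geq|Y|^{3^j}$, so that $S_0'$ is empty. Starting from $\lambda_i^{(0)}=0$, we construct $\lambda_1^{(j)},\dots,\lambda_d^{(j)}\in\Lambda'$ for $j\geq1$ such that
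\[\lambda_i^{(j)}-\lambda_i^{(j-1)}\in Y^{3^j-1}\Lambda',\qquad \max_i|\partial\lambda_i^{(j)}|\geq|Y|^{2\cdot3^j}\ \text{ on }S_j'.\]
Modulo $Y^{3^j+1}\widehat B$, the element $a$ is an $A^+$-linear combination of some $f_1,\dots,f_r\in\Lambda'$. Hence $\max_l|\partial f_l|\geq|Y|^{3^j}$ on $S_j'$. Apply Lemma \ref{generic} on $S_j'$, with $\epsilon=1$, to the $\partial\lambda_i^{(j-1)}$ and the $Y^{3^j-1}\partial f_l$. Then $\lambda_i^{(j)}:=\lambda_i^{(j-1)}+Y^{3^j-1}\sum_lc_{il}f_l$ has the required properties.

Let $\lambda_i\in\Lambda'$ be the limit. Since $3^{j+1}-1>2\cdot3^j$ for $j\geq1$, we still have $\max_i|\partial\lambda_i|\geq|Y|^{2\cdot3^j}$ on $S_j'$. Outside $S_{j-1}'$ we have $|\partial a|^6<|Y|^{2\cdot3^j}$. Hence $|\partial a|^6\leq\max_i|\partial\lambda_i|$ at every rank one point. Lemma \ref{division}(ii), applied to $h=Y(\partial a)^6$ in $A'^\circ$, proves the claim.

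\textbf{Step 2.} The ring $A'$ is integral over its perfect subring $A\Lambda'$. Let $x,x'$ be homomorphisms from $A'$ to a field which agree on $A\Lambda'$. They agree on $A'^Q$, so $x'=x\circ g$ for some $g\in Q$. Then $x$ kills $(g-1)\Lambda'$. By Step 1 it kills $(g-1)A'$, so $x=x'$. Therefore $\Spec A'\to\Spec A\Lambda'$ is integral, surjective and radicial. Such a morphism of perfect schemes is an isomorphism \cite[Lemma~3.8]{BSproj}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fargues}]
By Proposition \ref{algebraic}, $A\otimes\Lambda'\to A'$ is a surjection of perfect $k$-algebras. By Lemma \ref{finite} the map
\[A\otimes D^+(V)=(A\otimes\Lambda'\otimes V)^Q\longrightarrow(A'\otimes V)^Q=(m_*\cF_V)^G(S)\]
is surjective. The affinoids $S$ form a basis of the topology, which proves generation.

A point of $Z_E$ where $\log|t_i|/\log|t_j|\notin q^\Z$ for $i\neq j$ has trivial stabilizer in $\cG$. By \eqref{separate}, $Q$ acts faithfully on the domain $\Lambda'$. Galois descent for its fraction field shows that $D^+(V)$ has generic rank $\dim V$ over $\Lambda$.

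Now let $K$ be unramified and let $\cF$ be an equivariant bundle with coefficients in a finite field $\F\supseteq\F_q$, as in \cite{Loc}. The element $(p,\dots,p)$ acts as the $q$-Frobenius of the $\F_q$-form of $\zlt$. By \cite[Prop.~3.2.7]{KL}, $\cF$ therefore comes from an equivariant $\F$-local system on this form. The local system descends to $(\Spd K)^d$ and carries partial Frobenius structures. By Drinfeld's lemma (\cite[Lecture~16]{SW}, \cite{CKZ}) such local systems are representations of $G_K^d$. Taking $S_d$ into account, $\cF=\cF_V$ for a representation $V$ of $G_K^d\rtimes S_d$ over $\F$.

The conclusion is insensitive to finite extensions of $\F$, so we may assume that $E$ with its $W$-action is defined over $\F$. Theorem \ref{purity}(ii) holds over $\F$, as one sees by applying an $\F$-linear projection $k\to\F$ to the coefficients. The rest of the argument does not use that $k$ is algebraically closed, and applies over $\F$ without change.
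\end{proof}

\section{The representations \texorpdfstring{$\Pi(V)$}{Pi(V)}}

We define $\Pi(V)$ as a space of Poincar\'e series of polar parts and prove Theorem \ref{main}.

\subsection{Polar parts}

We give the definition and the three lemmas on which the proof rests.

Let $\Omega:=(E/\cO_E)^{\otimes d}$. It is a discrete $R$-module with a smooth semilinear action of $\cW$, and it has the basis $t^{-a}$ with $a\in\Z[1/p]_{>0}^d$. Let
\[\hO:=\varprojlim_{\epsilon\to0}\Omega/\Omega[u^\epsilon].\]
Its elements are the formal sums $\sum c_at^{-a}$ having, for each $\epsilon$, only finitely many terms with $\min a_i>\epsilon$. Both $R$ and $\cW$ act on $\hO$, and $\n\hO\subseteq\Omega$.

Let $\sg$ be the character of $\cW$ which is the signature on $S_d$ and which, on each factor $W$, is unramified and sends Frobenius to $(-1)^{d-1}$. Put $\Omega(V):=\Omega\otimes V\otimes\sg$ and $\hO(V):=\hO\otimes V\otimes\sg$. When $g$ goes to infinity in $\cG/\cG_0$, the smallest entry of $g(a)$ tends to $0$. So we have a $\Lambda$-linear $K^\times$-equivariant map
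\[\Theta:\Omega(V)^{\cG_0}\longrightarrow\hO(V)^{\cG},\qquad w\longmapsto\sum_{g\in\cG/\cG_0}g(w).\]
It is related to the Poincar\'e series of \S~\ref{sections} by
\begin{equation}\label{projection}
\Theta(xv)=\Theta(x)v\qquad\big(x\in\n^{\cG_0},\ v\in\hO(V)^{\cG}\big).
\end{equation}
We define
\[\Pi(V):=\m\cdot\Theta\big(\Omega(V)^{\cG_0}\big).\]
This is a smooth representation of $P$, and $\m\Pi(V)=\Pi(V)$.

Write $\pol$ for the map which keeps the terms of a Laurent series whose exponents are all negative. Corollary \ref{lift}(i) shows that
\begin{equation}\label{polar}
\Pi(V)=\m\cdot\Theta\big(\pol((R[1/u]\otimes V)^{\cG_0})\big).
\end{equation}
Enlarging $E$ does not change $(R[1/u]\otimes V)^{\cG_0}$ and induces an injection on $\hO$. So $\Pi(V)$ does not depend on $E$. The functor $\Pi$ is additive and preserves injections. It preserves surjections by Corollary \ref{lift}(i).

\begin{lem}\label{omega}\
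\begin{enumerate}
\item A nonzero $R$-submodule of $\hO(V)$ contains a nonzero element of the form $t^{-a}\otimes v$. No nonzero element of $\hO(V)$ is killed by $\n$ or by $\m$.
\item The $\cW$-stable $R$-submodules of $\Omega(V)$ are the $\Omega(V')$ for the subrepresentations $V'\subseteq V$.
\item We have $\End_R(\Omega)=R$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Multiplying a nonzero element by a small power of $u$ gives a nonzero finite sum $\sum t^{-a}\otimes v_a$. Let $a$ be the lexicographically largest exponent which occurs. For small $\epsilon$, multiplication by $t^au^{-\epsilon}$ kills all the other terms and leaves $u^{-\epsilon}\otimes v_a$. Such an element is not killed by the $p^e$-th root of a given nonzero element of $R$ if $e$ is large.

(ii) Let $M$ be such a submodule and put $V':=\{v:\Omega\otimes v\subseteq M\}$. Passing to $V/V'$, we may assume that $V'=0$. If $M\neq0$, it contains some $t^{-a}\otimes v\neq0$. There is $g\in\cW$ which acts trivially on $V\otimes\sg$ and multiplies all exponents by some $q^e>1$. The elements $g^n(t^{-a})$ generate $\Omega$ over $R$, so $v\in V'$, a contradiction.

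(iii) The submodule killed by $(t_1^{a_1},\dots,t_d^{a_d})$ is $Rt^{-a}\cong R/(t_1^{a_1},\dots,t_d^{a_d})$. It is preserved by every endomorphism, and we pass to the limit over $a$.
\end{proof}

\begin{lem}\label{nonzero}
If $M\subseteq\Omega(V)$ is a nonzero $\cG_0$-stable $R$-submodule, then $\m\cdot\Theta(M^{\cG_0})\neq0$.
\end{lem}
\begin{proof}
Choose $a$ such that the $\cG_0$-stable space $\{v:t^{-a}\otimes v\in M\}$ is nonzero. Let $\theta_i:\cG_0\to k^\times$ be the tame character given by the constant term of $g(t_i)/t_i$. The common kernel of the $\theta_i$ is a normal pro-$p$ subgroup. So our space contains an eigenvector $v$ of $\cG_0$, with character $\prod\theta_i^{n_i}$ for some integers $n_i$.

Let $e$ be a common multiple, prime to $p$, of the orders of the $\theta_i$. Choose $b_i\in n_i+e\Z[1/p]$ such that $0<b_i\leq a_i$ and $b_i/b_j\notin q^\Z$ for $i\neq j$. By compactness of $\cG_0$, there is $r>0$ such that $t^{-b}\otimes v$ is invariant in $(t^{-b}R/t^{-b}R_{\geq r})\otimes v$. For each $\epsilon\in p^\Z$, Corollary \ref{lift}(i) gives an invariant $w\in t^{-b}R\otimes v$ congruent to $Y_1^\epsilon t^{-b}\otimes v$. Then $\pol(w)\in M^{\cG_0}$. Fix a monomial $t^c$ occurring in $Y_1$. For small $\epsilon$, the monomial $t^{\epsilon c-b}$ occurs in $\pol(w)$.

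Let $g\in\cG\setminus\cG_0$. By the choice of $b$ we have $g(b)\neq b$. The entries of $g(b)$ and of $b$ have the same product, so $g(b)_i<b_i$ for some $i$. All entries of $g(b)$ lie in the closed discrete subset $\bigcup_jb_jq^\Z$ of $\mathbb R_{>0}$. Hence $g(b)_i<b_i-\epsilon c_i$ if $\epsilon$ is smaller than a bound independent of $g$. As $g(w)\in t^{-g(b)}R\otimes V$, the monomial $t^{\epsilon c-b}$ does not occur in $g(w)$. So $\Theta(\pol(w))\neq0$, and we conclude by Lemma \ref{omega}(i).
\end{proof}

\begin{lem}\label{descent}
For every $\Lambda$-submodule $\pi\subseteq\hO(V)^{\cG}$ we have $\m\cdot\Theta\big((\n\pi)^{\cG_0}\big)\subseteq\pi$.
\end{lem}
\begin{proof}
An element $w\in(\n\pi)^{\cG_0}$ lies in the image of a $\cG_0$-equivariant map
\[(u^\epsilon R)^r\longrightarrow\Omega(V),\qquad(x_i)\longmapsto\textstyle\sum x_iv_i,\]
with $v_i\in\pi$. For $\lambda\in\m$, Corollary \ref{lift}(i) gives $\lambda w=\sum x_iv_i$ with $x_i\in\n^{\cG_0}$. By \eqref{projection}, $\lambda\Theta(w)=\sum\Theta(x_i)v_i$. This lies in $\pi$, because $\Theta(x_i)\in R^{\cG}=\Lambda$.
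\end{proof}

\subsection{Irreducibility and full faithfulness}

We prove parts (i)--(iv) of Theorem \ref{main}.

Part (i) follows from Lemmas \ref{omega}(i) and \ref{nonzero}, since a nonzero finite-dimensional smooth representation of $N$ has nonzero invariants. Next we claim that
\begin{equation}\label{generate}
\n\Pi(V)=\Omega(V).
\end{equation}
By Lemma \ref{omega}(ii) the left side is $\Omega(V')$ for some $V'$. Then $\n$ kills the quotient $\Pi(V/V')$ of $\Pi(V)$. So this quotient is zero, and $V'=V$ by (i). In particular $V'\mapsto\Pi(V')$ is injective on the subrepresentations of $V$.

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $\pi\subseteq\Pi(V)$ be a subrepresentation. By Lemmas \ref{omega} and \ref{descent} there is $V'\subseteq V$, nonzero if $\pi$ is nonzero, with
\begin{equation}\label{sandwich}
\n\pi=\Omega(V'),\qquad\Pi(V')\subseteq\pi.
\end{equation}
So $\Pi(V)$ is irreducible if $V$ is. The converse follows from the injectivity just noted.
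\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
An element $h\in(R\otimes\Hom(V_1,V_2))^{\cG}$ defines a map $\hO(V_1)\to\hO(V_2)$ which commutes with $\Theta$. It thus induces a $\Lambda$-linear map $\Pi(V_1)\to\Pi(V_2)$, which determines $h$ by \eqref{generate} and Lemma \ref{omega}(iii).

Conversely, let $\psi:\Pi(V_1)\to\Pi(V_2)$ be $N$-equivariant, that is, $\Lambda$-linear. Let $\pi\subseteq\Pi(V_1\oplus V_2)$ be its graph. The $\cG$-stable $R$-module $\n\pi$ surjects onto $\Omega(V_1)$ by \eqref{generate}. Put $M:=\n\pi\cap\Omega(V_2)$. By Lemma \ref{descent},
\[\m\cdot\Theta(M^{\cG_0})\subseteq\pi\cap\hO(V_2)=0,\]
so $M=0$ by Lemma \ref{nonzero}. Thus $\n\pi$ is the graph of an $R$-linear $\cG$-equivariant map $\Omega(V_1)\to\Omega(V_2)$. By Lemma \ref{omega}(iii) this map is given by some $h$ as above. For $v\in\Pi(V_1)$ the element $\psi(v)-hv$ is killed by $\n$, hence is zero. This proves the formula for $\Hom_N$.

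The map $\psi$ is $P$-equivariant if and only if $h$ is fixed by $\cW$. In that case the coordinates of $h$ are fixed by an element which multiplies all exponents by some $q^e>1$, so they are constant. Hence $\Hom_P(\Pi(V_1),\Pi(V_2))=\Hom_{\cW}(V_1,V_2)$.
\end{proof}

\begin{lem}\label{theta}
If $p>d$, then $\Theta(\n^{\cG_0})=\m$.
\end{lem}
\begin{proof}
The left side is an ideal $\mathfrak t$ of $\Lambda$ which is stable under $p$-th roots. The stabilizer in $\cG$ of a geometric point of $Z_E$ embeds in $S_d$, so its order is nonzero in $k$. In the value of $\Theta(x)$ at this point, each $\cG_0$-orbit of its $\cG$-orbit is counted with that multiplicity. By Lemma \ref{independent}, $\mathfrak t$ has no zero on $\zok$.

As $\zok$ is quasi-compact, there are $f_1,\dots,f_r\in\mathfrak t$ and $e\geq1$ with $|Y_j|^e\leq\max|f_i|$ on $\zok$ for all $j$. Put $e':=e(r+d+1)$. By Lemma \ref{division}(i) we have $Y_j^{e'}\in\mathfrak t+(Y_1^{e'+1},\dots,Y_d^{e'+1})$ for all $j$. Nakayama's lemma gives $Y_j^{e'}\in\mathfrak t$, and taking roots we get $\mathfrak t=\m$.
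\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iv)]
Let $\pi$ and $V'$ be as in \eqref{sandwich}. By Lemma \ref{theta} and \eqref{projection},
\[\m\pi=\m\cdot\Theta(\n^{\cG_0})\pi\subseteq\m\cdot\Theta\big(\Omega(V')^{\cG_0}\big)=\Pi(V').\]
So $\m\pi=\Pi(V')$, which gives the bijection. For a given $V'$, the kernel $\pi$ of $\Pi(V)\to\Pi(V/V')$ lies between $\Pi(V')$ and $\hO(V')$. Hence $\n\pi=\Omega(V')$ and $\m\pi=\Pi(V')$, which is the last assertion.
\end{proof}

\subsection{The surjection \texorpdfstring{$D_{A_\infty}(V)\to\Pi(V)$}{onto Pi(V)}}\label{surjection}

We assume that $K$ is unramified and prove Theorem \ref{main}(v).

By \cite[Prop.~2.4.4]{BHHMS}, $m_E^{-1}(\zgen)$ is the disjoint union, indexed by $\cG/\cG_0$, of the translates of
\[U:=\{|t_i|=|t_1|^{p^{i-1}}\text{ for all }i\}.\]
So $D_{A_\infty}(V)=(\cO(U)\otimes V)^{\cG_0}$. The ring $\cO(U)$ consists of the series $\sum c_at^a$ in which $\sum_ip^{i-1}a_i\to\infty$. The map $\pol:\cO(U)\to\Omega$ is the continuous extension of $E^{\otimes d}\to(E/\cO_E)^{\otimes d}$. It is therefore $R$-linear and equivariant for the stabilizer of $U$ in $\cW$. This stabilizer surjects onto $K^\times$. It is generated by $I^d$ and the product of a $d$-cycle with a Frobenius in one factor, so $\sg$ is trivial on it. Hence
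\[\Theta\circ\pol:D_{A_\infty}(V)\longrightarrow\hO(V)^{\cG}\]
is $\Lambda$-linear and $P$-equivariant. Its image contains $\Pi(V)$ by \eqref{polar}, as $R[1/u]\subset\cO(U)$. It is contained in $\Pi(V)$ because $Y_1$ is invertible in $A_\infty$. This completes the proof of Theorem \ref{main}.

\section{The unramified quadratic case}

We prove Theorem \ref{quad}. So $K$ is unramified, $d=2$ and $p>2$, and we write $V:=V_\rho$ and $\cF:=\cF_V$. If $\rho$ is reducible we take $E=E_0$. If $\rho$ is irreducible it is tame, and we take $E$ such that $e:=|H|$ is prime to $p$ and $t^e=T$. In both cases $(p,p^{-1})$ has a lift $\phi\in\cG$ with $\phi(t_1^at_2^b)=t_1^{qa}t_2^{b/q}$. A subscript $\phi$ denotes coinvariants, that is, $H^1(\phi^\Z,-)$. We put $\Delta:=G\cap(K^\times)^2$.

\subsection{The connecting map}

We show that $\delta$ is surjective and compute the composition \eqref{comp} in terms of polar parts.

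For $n\in\Z$ consider the following circles and annuli in $Z_E$:
\[\cC_n:=\{|t_2|=|t_1|^{p^{2n+1}}\},\qquad\cA_n:=\{|t_1|^{p^{2n+1}}\leq|t_2|\leq|t_1|^{p^{2n-1}}\}.\]
The two affinoids $|Y_2|\leq|Y_1|$ and $|Y_1|\leq|Y_2|$ cover $\zok$. They meet in $\zgen$, whose preimage is $\coprod_n\cC_n$. The set of rank one points strictly between $\cC_{n-1}$ and $\cC_n$ is connected, and $|Y_1|\neq|Y_2|$ on it. So $\cA_n$ maps to one of the two affinoids. The element $(p,1)$ shifts $n$ by one and exchanges the affinoids. Their preimages are therefore the union of the $\cA_n$ with $n$ even and the union of those with $n$ odd. By its definition in \cite[\S~4.3]{Loc}, $\delta$ is then the connecting map in $G$-cohomology of the Mayer--Vietoris sequence
\[0\longrightarrow\cF(\zlt)\longrightarrow\prod_n\cF(\cA_n)\longrightarrow\prod_n\cF(\cC_n)\longrightarrow0.\]
Here $\cF(\cA_n)$ stands for $(\cO(\cA_n)\otimes V)^{H^2}$, and likewise for $\cC_n$.

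\begin{lem}\label{onto}
The map $\delta$ is surjective.
\end{lem}
\begin{proof}
It suffices to show that the middle term has no continuous $H^1$. As $p>2$, we may replace $G$ by $\Delta$. The operator $\phi$ shifts $n$ by two. So $\phi-1$ is surjective on the middle term, with kernel isomorphic to $\cF(\cA_0)\oplus\cF(\cA_1)$. By inflation and restriction, the group in question embeds in $\bigoplus_{n=0,1}H^1_{\cts}(\cG_0,\cO(\cA_n)\otimes V)$. This is zero by Corollary \ref{lift}(ii), since one of the $Y_i$ is invertible on $\cA_n$.
\end{proof}

Let $\m_E$ be the maximal ideal of $\cO_E$. The module $\overline\Omega:=(E/\m_E)^{\otimes2}$ has the basis $t^{-a}$ with $a_1,a_2\geq0$. Let $\bpol$ be the corresponding truncation of Laurent series. Put
\[\overline M:=(\overline\Omega\otimes V)^{H^2},\qquad M:=(\Omega\otimes V)^{H^2},\qquad M^\partial:=\ker(\overline M\to M).\]
By \eqref{positive}, $\m$ kills $M^\partial$.

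\begin{prop}\label{compare}
The map $\bpol$ induces an isomorphism $\cF(\zlt)_\phi\cong\overline M_\phi$, and $M^\partial_\phi$ embeds in $\overline M_\phi$. With these identifications, $\Sigma(\rho)^N=\Sigma(\rho)\cap M^\partial_\phi$ and $\Sigma(\rho)/\Sigma(\rho)^N\cong\Pi(V)$.
\end{prop}
\begin{proof}
Taking $H^2$-invariants is exact. A series in $\cO(Z_E)\otimes V$ killed by $\bpol$ is a sum $x+y$, where the exponents of $x$ satisfy $a_1>0$ and $a_1\geq a_2$, and those of $y$ satisfy $a_2>0$ and $a_2>a_1$. The series $\sum_{n\geq0}\phi^n(x)$ and $\sum_{n<0}\phi^n(y)$ converge, as in \cite[Lemma~4.2.1]{Loc}. So $\phi-1$ is surjective on the kernel of $\bpol$, which gives the first assertion.

As $\phi^\Z$ permutes the basis of $\Omega$ freely, $\phi-1$ is injective on $M$, and $\sum_{n\in\Z}\phi^n$ embeds $M_\phi$ in $\hO\otimes V$. In particular the sequence
\[0\longrightarrow M^\partial_\phi\longrightarrow\overline M_\phi\longrightarrow M_\phi\longrightarrow0\]
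is exact.

Let $s=(s_n)\in(\prod_n\cF(\cC_n))^G=D_{A_\infty}(V)$. Write $s_n=(-1)^n(x_n-x_{n+1})$ with $x_n\in\cF(\cA_n)$. Up to a fixed sign, $\res\delta(s)$ is the class of the global section whose restriction to $\cA_2$ is $\phi(x_0)-x_2$. Its image in $\overline M_\phi$ is
\begin{equation}\label{explicit}
\bpol(x_0)-\bpol(x_2)=\bpol(s_0)-\bpol(s_1).
\end{equation}
We have $s_1=g(s_0)$ for some $g\in\cG$ with $\sg(g)=-1$. So the image of \eqref{explicit} in $\hO\otimes V$ is $\Theta(\pol(s_0))$. Thus the surjection of \S~\ref{surjection} factors through a surjection $\Sigma(\rho)\to\Pi(V)$ with kernel $\Sigma(\rho)\cap M^\partial_\phi$. This kernel is killed by $\m$, and $\Pi(V)^N=0$. Hence it is $\Sigma(\rho)^N$.
\end{proof}

Formula \eqref{explicit} is also valid over a finite field of definition $\F$, and it is continuous in $s$ for the discrete topology on the target. So $\Sigma(\rho)$ is the extension of scalars to $k$ of the representation over $\F$ considered in \cite{Loc}.

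\subsection{The unipotent invariants}

We finish the proof of Theorem \ref{quad} by computing $\Sigma(\rho)\cap M^\partial_\phi$.

In both cases of the theorem $V$ is irreducible, hence so is $\Pi(V)$. If $\rho$ is irreducible, then $\rho^H=0$, because $W/H$ is abelian. Neither factor of $H^2$ has invariants in $V$, so $M^\partial=0$. This proves (i).

Now let $\rho$ be reducible with $\chi\neq1$. Then $E=E_0$, and $\Delta\cong K^\times$ acts on $V$ by $\chi\oplus\chi^{-1}$. All cohomology below is continuous. The $G$-stable subspace $(E\otimes1+1\otimes E)\otimes V$ of $\cF(\zlt)$ surjects onto the discrete module $M^\partial$. The kernel is $(\m_E\oplus\m_E)\otimes V$. On it $\phi-1$ is a topological automorphism, so it has no cohomology. Every class in $H^1(G,M^\partial)$ thus lifts to $H^1(G,\cF(\zlt))$. By Lemma \ref{onto}, the image of
\[\res:H^1(G,M^\partial)\longrightarrow H^1(\phi^\Z,M^\partial)^G\]
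is contained in $\Sigma(\rho)$.

We have $(M^\partial)^\phi=V^\phi$. If this space is nonzero, then $\chi(p)=1$, so $\chi$ is nontrivial on the roots of unity of order prime to $p$. In either case $H^*(G/\phi^\Z,V^\phi)=0$, so the map $\res$ above is bijective. As $\Sigma(\rho)$ consists of $G$-invariant classes, Proposition \ref{compare} gives
\[\Sigma(\rho)^N\cong H^1(G,M^\partial).\]

The module $M^\partial$ is the quotient of $(E/\m_E\oplus E/\m_E)\otimes V$ by a submodule on which $\Delta$ acts by $\chi\oplus\chi^{-1}$. This submodule has no cohomology, since $\chi\neq1$. The two summands are exchanged by $S_2$, so Shapiro's lemma gives
\[H^1(G,M^\partial)\cong H^1\big(K^\times,(E/\m_E)\otimes(\chi\oplus\chi^{-1})\big).\]
Let $\F\supseteq\F_q$ be a finite field containing the values of $\chi$. By the Artin--Schreier sequence, the Galois cohomology of $\F(\chi^{\pm1})$ is the cohomology of $K^\times$ acting on the perfectoid Lubin--Tate module $\F\pp{T^{1/p^\infty}}(\chi^{\pm1})$. Dividing this module by the series of positive valuation does not change its cohomology, because $\phi-1$ is invertible on them. After extending scalars to $k$, we obtain
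\[\Sigma(\rho)^N\cong H^1(G_K,\chi)\oplus H^1(G_K,\chi^{-1}).\]
By the Euler characteristic formula and local duality, the $H^1$ of a nontrivial character of $G_K$ has dimension $2$, except for the cyclotomic character, where it has dimension $3$. This completes the proof of Theorem \ref{quad}.

\end{document}
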